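\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dir}{dir}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}

\title{The sharp large-deviation rate for the rank of a random matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an $n\times n$ matrix with independent real entries, none of which
has an atom of mass greater than $b<1$. We prove that
$\PP\{\rank A\le n-k\}\le(b+o(1))^{nk}$, uniformly over $1\le k\le n$ and over
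the laws of the entries. The base $b$ is optimal for every $k$. In particular,
a random sign matrix has corank at least $k$ with probability
$(1/2+o(1))^{nk}$ for all $1\le k\le n-1$, as conjectured by Vu and by Hunter,
Kwan, Sauermann and Sawhney.
\end{abstract}

\maketitle

\section{Introduction}

Fix $b\in(0,1)$. We study random matrices $A=(A_{ij})$ with independent real
entries satisfying
\begin{equation}\label{atom}
 \sup_{x\in\R}\PP\{A_{ij}=x\}\le b\qquad\text{for all }i,j.
\end{equation}
The entries need not be identically distributed, and no moments are assumed.

\subsection*{Previous results}
Kahn, Koml\'os and Szemer\'edi \cite{KKS} proved that a uniformly random
$n\times n$ sign matrix is singular with exponentially small probability.
Rudelson \cite{Rud} proved
\begin{equation}\label{old}
 \PP\{\rank A\le n-k\}\le e^{-cnk}
\end{equation}
for iid subgaussian entries and $k\le c\sqrt n$. Hunter, Kwan, Sauermann and
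Sawhney \cite{HKSS} proved \eqref{old} for sign matrices and all $k$.
Polavarapu \cite{Pol}, using \cite{HKS} for bounded $k$, proved it for all $k$
under \eqref{atom} alone, with an unspecified $c=c(b)>0$. Liang, Yu and Yu
\cite{LYY} obtained a symmetric analogue.

For sign matrices the conjectured answer is
\begin{equation}\label{conj}
 \PP\{\rank A\le n-k\}=(1/2+o(1))^{nk};
\end{equation}
see Vu \cite{Vu}, and \cite[Section 1.1]{HKSS}, where it is posed for all $k$.
The case $k=1$ is Tikhomirov's theorem \cite{Tik}. For iid Bernoulli entries,
the sharp rate was found by Jain, Sah and Sawhney \cite{JSS2} for fixed $k$,
and by Song and Wang \cite{SW} for $k=o(\sqrt{\log n})$. For $k=1$ and iid
entries with a fixed finitely supported law, exact asymptotics are known
\cite{JSS1,HSW}. For $k=1$ and entries that satisfy \eqref{atom} and take
values in a common set of bounded size, Bourgain, Vu and Wood \cite{BVW}
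proved the bound $(\sqrt b+o(1))^n$.

\subsection*{New results}
We obtain the optimal constant in \eqref{old}, for every $k$ and in the full
generality of \cite{Pol}.

\begin{theorem}\label{main}
For every $b\in(0,1)$ and $\varepsilon>0$ there is $n_0=n_0(b,\varepsilon)$
with the following property. If $n\ge n_0$ and $A$ is an $n\times n$ matrix
with independent real entries satisfying \eqref{atom}, then
\[
 \PP\{\rank A\le n-k\}\le(b+\varepsilon)^{nk}\qquad\text{for all }1\le k\le n.
\]
\end{theorem}

If every entry vanishes with probability $b$, then the first $k$ rows vanish
with probability $b^{nk}$. So the base $b$ cannot be lowered for any $k$. To
our knowledge, Theorem~\ref{main} is new in this generality even for $k=1$.

\begin{corollary}\label{iid}
Let the entries of $A$ be iid copies of a fixed real random variable $\xi$
whose largest atom has mass $b\in(0,1)$, and let $1\le k=k(n)\le n-1$. Then
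\[
 \PP\{\rank A\le n-k\}=(b+o(1))^{nk}
\]
in each of the following cases: $\xi$ is uniform on a finite set;
$\PP\{\xi=0\}=b$; $k\to\infty$. In particular, \eqref{conj} holds uniformly
for $1\le k\le n-1$.
\end{corollary}

\begin{corollary}\label{rect}
Let $N\ge n\ge n_1(b,\varepsilon)$, and let $A$ be an $n\times N$ matrix with
independent real entries satisfying \eqref{atom}. Then
$\PP\{\rank A\le n-k\}\le(b+\varepsilon)^{Nk}$ for all $1\le k\le n$.
\end{corollary}

\subsection*{Method}
Let $V$ be the column span of $A$, and suppose that a fresh column falls in
$V$ with probability about $\rho$. As in \cite{KKS,HKSS,Pol}, we sort the
subspaces $V$ by $\rho$ and use columns of $A$ to complete a subspace of $V$
to all of $V$. This reduces the problem to describing a subspace of $V$ with
fewer than $1/\rho$ choices per dimension. Those papers obtain a saving by
comparison with a lazy random vector, which loses a constant in the exponent.
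We instead build the subspace one coordinate at a time. As in \cite{Tik}, if
$\rho$ is much larger than $b^n$, then for many coordinates two different
values must both contribute to $\rho$.

In Section~\ref{sec:large} we save a factor $b^k$ at almost every such
coordinate, up to an error $e^{o(n)}$. This settles the case where $k$ is
proportional to $n$. In Sections~\ref{sec:ball} and~\ref{sec:small} we treat
small $k/n$. There we either save a factor $e^{-Mk}$, with $M$ arbitrarily
large, at linearly many coordinates, or we reach a subspace of linear
codimension, to which Section~\ref{sec:large} applies. None of the random
matrix results quoted above is used.

\section{Preliminaries}

Throughout, $n$ is large. A \emph{flat} is a nonempty affine subspace $F$, and
$\dir F=F-F$ is its direction space. For $I\subseteq[n]$ we regard $\R^I$ as a
coordinate subspace of $\R^n$, and we write $\R^t=\R^{[t]}$. The standard
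basis vectors are $\be_i$. We use two classical facts.
\begin{itemize}
\item (Odlyzko \cite{Odl}.) A vector with independent coordinates whose atoms
have mass at most $b$ lies in a given flat of codimension $d$ with probability
at most $b^d$.
\item (Erd\H os \cite{Erd}.) A sum of $m$ independent variables, each uniform
on two distinct reals, has atoms of mass at most
$\binom{m}{\lfloor m/2\rfloor}2^{-m}\le(m+1)^{-1/2}$.
\end{itemize}

Put $q=\lceil1/b\rceil\ge2$ and $r=1-(q-1)b$, so that $0<r\le\min(b,1/2)$.
Call a law on $\R$ \emph{basic} if it consists of $q-1$ atoms of mass $b$ and
one further atom of mass $r$.

\begin{lemma}
It suffices to prove Theorem~\ref{main} when every entry has a basic law.
\end{lemma}

\begin{proof}
Let $\lambda$ be a law with atoms of mass at most $b$, and let $g$ be a Borel
function taking finitely many values. Choose $x_1,\dots,x_q$ so that $x_i$
maximizes $g$ on $\R\setminus\{x_1,\dots,x_{i-1}\}$. Then
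\[
 \int g\,d\lambda\le g(x_q)+\sum_{i<q}\lambda(\{x_i\})\bigl(g(x_i)-g(x_q)\bigr)
 \le b\sum_{i<q}g(x_i)+r\,g(x_q).
\]
By uniform approximation, for every bounded Borel $g$ the integral
$\int g\,d\lambda$ is at most the supremum of the integrals of $g$ against
basic laws. As a function of the law of one entry, $\PP\{\rank A\le n-k\}$ is
such an integral. Now replace the entries one at a time.
\end{proof}

In Sections 2--5 all entries have basic laws. Let $\mu^1,\dots,\mu^n$ be the
laws of the columns, and let $V_A$ be the column span.

\begin{lemma}\label{complete}
For every linear subspace $Z$ and every $\theta>0$,
\[
 \PP\Bigl\{\codim V_A=k,\ Z\subseteq V_A,\ \max_j\mu^j(V_A)\le\theta\Bigr\}
 \le\binom{n}{k+\dim Z}\theta^{k+\dim Z}.
\]
\end{lemma}

\begin{proof}
On this event, $Z$ together with some $n-k-\dim Z$ columns spans $V_A$. Fix
the indices of these columns and condition on their values. This determines
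the candidate $V$ for $V_A$. If $\max_j\mu^j(V)\le\theta$, the other columns
all lie in $V$ with probability at most $\theta^{k+\dim Z}$.
\end{proof}

For $\mu\in\{\mu^1,\dots,\mu^n\}$ and a power of two $\rho\in[r^n/2,1]$,
define the \emph{class}
\[
 \mathcal V=\mathcal V(k,\mu,\rho)
 =\{V:\ \codim V=k,\ \mu(V)\ge\rho,\ \mu^j(V)\le2\rho\text{ for all }j\}.
\]
For each $k$ there are $O_b(n^2)$ classes. If $\codim V_A=k$, then $V_A$
belongs to one of them, because $\mu^1(V_A)\ge r^n$. Given $\rho$, the
\emph{weight} of a family $\mathcal F$ of flats is
$\wt\mathcal F=\sum_{F\in\mathcal F}\rho^{\dim F}$. Lemma~\ref{complete} gives
\begin{equation}\label{weight}
 \PP\{V_A\in\mathcal V\text{ and }V_A\supseteq\dir F
 \text{ for some }F\in\mathcal F\}\le4^n\rho^k\wt\mathcal F .
\end{equation}
Once a class is fixed, we work only with the product measure $\mu$. Let
$X\sim\mu$, let $\Omega_i$ be the support of $X_i$, and let
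$\Omega=\prod_i\Omega_i$. We write $X_I$, $\mu_I$, $\Omega_I$ for the
projections to $\R^I$.

\section{Corank proportional to $n$}\label{sec:large}

In this section, all $O(\cdot)$ and $o(\cdot)$ terms depend only on $b$ and
$n$.

\begin{proposition}\label{large}
For all $1\le k\le n$, we have $\PP\{\rank A=n-k\}\le b^{nk}e^{o(n^2)}$.
\end{proposition}

Let $p=\log n$. For a subspace $Z\subseteq\R^n$ and $0\le t\le n$, let
$f_{t,Z}$ be the probability mass function of the image of $X_{[t]}$ in
$\R^n/Z$, and put
\[
 N_t(Z)=\|f_{t,Z}\|_p=\Bigl(\sum_y f_{t,Z}(y)^p\Bigr)^{1/p}.
\]
Then $N_0(Z)=1$, and
\begin{equation}\label{conv}
 f_{t,Z}(y)=\sum_{a\in\Omega_t}\PP\{X_t=a\}\,f_{t-1,Z}(y-a\be_t).
\end{equation}
Since merging atoms cannot decrease the $\ell^p$ norm, we have
\begin{equation}\label{mono}
 bN_{t-1}(Z)\le N_t(Z)\le N_{t-1}(Z),
 \qquad N_t(Z)\le N_t(U)\ \text{ if }Z\subseteq U.
\end{equation}

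\subsection{Two counting lemmas}
For subspaces $Z\subseteq U$, let $\nu(U,Z)\ge1$ be the number of cosets of
$Z$ that meet $U\cap(\Omega-\Omega)$. Note that
$\Omega_I-\Omega_I\subseteq\Omega-\Omega$ for every $I$.

\begin{lemma}\label{chain}
If $U_0\subseteq\dots\subseteq U_m$ are subspaces and $m\le n$, then
$\prod_{i=1}^m\nu(U_i,U_{i-1})\le(n+1)^{q^2n}$.
\end{lemma}

\begin{proof}
For each $i$, choose representatives in $U_i\cap(\Omega-\Omega)$ of the cosets
counted by $\nu(U_i,U_{i-1})$. The sums $u_1+\dots+u_m$, with one
representative for each $i$, are distinct: reduction modulo $U_{m-1}$ recovers
$u_m$, and so on. Each coordinate of such a sum is a sum of $m$ elements of a
set of size at most $q^2$, so it takes at most $(m+1)^{q^2}$ values.
\end{proof}

The next lemma bounds the number of approximate periods of $f_{t,Z}$. Binary
subtrees were used in a related way by Zhelezov and P\'alv\"olgyi \cite{ZP},
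and the prediction rule in the proof is that of Littlestone \cite{Lit}. Put
$\kappa=\exp(-n^{5/6})$.

\begin{lemma}\label{periods}
Let $Z\subseteq\R^t$ be a subspace, let $f=f_{t,Z}$, and let
\[
 \Sigma_t(Z)=\Bigl\{v\in\R^t/Z:\ \sum_y\bigl(f(y)f(y+v)\bigr)^{p/2}
 \ge\kappa\|f\|_p^p\Bigr\}.
\]
Then $|\Sigma_t(Z)|\le e^{o(n)}\,b^{t-\dim Z}/N_t(Z)$.
\end{lemma}

\begin{proof}
The set $\Sigma=\Sigma_t(Z)$ is finite and contains $0$. Let $d=t-\dim Z$.
Identify $\R^t/Z$ with $\R^d$, using as a basis the images of $d$ of the
vectors $\be_1,\dots,\be_t$. Conditional on the other coordinates of $X$, the
image $Y\in\R^d$ of $X_{[t]}$ has independent coordinates with atoms of mass
at most $b$.

Define the \emph{depth} of a finite nonempty subset of $\R^d$ by induction on
$d$. It is $0$ if $d=0$. Otherwise, split the set into nonempty slices
according to the first coordinate, and let $D^*$ be the largest depth of a
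slice. The depth of the set is $D^*+1$ if at least two slices have depth
$D^*$, and is $D^*$ otherwise. Let $D$ be the depth of $\Sigma$.

\emph{The depth is small.}
Generate a random $W\in\Sigma$ one coordinate at a time. If there is a unique
deepest slice, move to it. Otherwise, choose between two fixed deepest slices
by a fair coin. Every outcome uses exactly $D$ coins.

Let $s=\lceil n^{1/6}\rceil$, and generate independent copies $W_1,\dots,W_s$
simultaneously. Let $m_i\le s$ be the number of copies that use a coin at
coordinate $i$. It is determined by the earlier coordinates, and
$\sum_im_i=sD$. Given the earlier coordinates of all copies, the $i$th
coordinate of $W_1+\dots+W_s$ has atoms of mass at most
$(1+m_i)^{-1/2}\le(1+s)^{-m_i/(2s)}$. Here we used Erd\H os's bound and the
concavity of the logarithm. By successive conditioning, for every $y$,
\[
 \EE\prod_{i=1}^d\Bigl(\mathbf 1\{(W_1+\dots+W_s)_i=y_i\}\,
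 (1+s)^{m_i/(2s)}\Bigr)\le1 .
\]
Thus $W_1+\dots+W_s$ has atoms of mass at most $(1+s)^{-D/2}$.

Work in $\ell^2(\R^d)$ with counting measure. Let $u=(f/\|f\|_p)^{p/2}$, a
unit vector supported on at most $q^n$ points, and let $(Kg)(y)=\EE g(y+W)$.
Since $W\in\Sigma$, we have $\|Ku\|_2\ge\langle u,Ku\rangle\ge\kappa$. The
operator $(K^*K)^s$ is convolution with the law of the difference of two
independent copies of $W_1+\dots+W_s$. The spectral theorem and Jensen's
inequality therefore give
\[
 \kappa^{2s}\le\langle u,K^*Ku\rangle^s\le\langle u,(K^*K)^su\rangle
 \le(1+s)^{-D/2}\|u\|_1^2\le(1+s)^{-D/2}q^n .
\]
Hence $D=O(n/\log n)$.

\emph{Translates of $\Sigma$ have small mass.}
Given the first $i-1$ coordinates of a vector, predict its $i$th coordinate as
follows. Among the elements of $\Sigma$ with these initial coordinates, select
a deepest slice and predict the corresponding value. If there are no such
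elements, predict $0$. Along an element of $\Sigma$ the depth never increases,
and it drops at each wrong prediction. So there are at most $D$ wrong
predictions. For fixed $y$, the probability that $Y-y$ is predicted correctly
at $d-j$ specified positions is at most $b^{d-j}$. Therefore
\begin{equation}\label{mass}
 \sum_{v\in\Sigma}f(y+v)\le\sum_{j\le D}\binom dj b^{d-j}\le e^{o(n)}b^d
 \qquad\text{for all }y.
\end{equation}

\emph{Conclusion.}
Let $S=\sum_yf(y)^p$. Jensen's inequality for the probability measure $f$
gives $\sum_yf(y)^{p-1}\le S^{(p-2)/(p-1)}$. For $v\in\Sigma$, the
Cauchy--Schwarz inequality then yields
\[
 \kappa^2S^2\le S^{(p-2)/(p-1)}\sum_yf(y)^pf(y+v).
\]
Summing over $v$ and using \eqref{mass}, we get
$|\Sigma|\,\kappa^2S^{1/(p-1)}\le e^{o(n)}b^d$. Finally,
$S^{1/(p-1)}=N_t(Z)^{p/(p-1)}\ge e^{-o(n)}N_t(Z)$, because $N_t(Z)\ge b^n$.
\end{proof}

\subsection{Proof of Proposition~\ref{large}}
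Fix a class $\mathcal V(k,\mu,\rho)$. We assign a subspace of $V$ to each
$V\in\mathcal V$, in such a way that the assigned subspaces form a family of
weight at most
\begin{equation}\label{goal}
 e^{o(n^2)}(b^n/\rho)^k .
\end{equation}
By \eqref{weight} and a sum over the classes, this proves the proposition.

Fix integers $0=t_0<\dots<t_m=n$ with $m=O(n^{1/4})$ and
$t_i-t_{i-1}\le n^{3/4}$. We call $(t_{i-1},t_i]$ the $i$th \emph{window}.

Put $\theta=\rho^{p/(p-1)}/4\ge e^{-o(n)}\rho$. For each $t$, fix a set
$H_t\subseteq\Omega_{[t]}$ with
\[
 |H_t|=O(n^2/\theta)\le e^{o(n)}/\rho
\]
that meets every set $F\setminus F'$ of $\mu_{[t]}$-measure at least $\theta$,
where $F$ is a flat and $F'$ is a flat or is empty. A random sample from
$\mu_{[t]}$ has this property with positive probability. Indeed, the
intersection of a flat with $\Omega_{[t]}$ is determined by at most $n+1$ of
its points, so there are only $e^{O(n^2)}$ sets to meet. The sets $H_t$ do not
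depend on $V$.

Now let $V\in\mathcal V$, and put $k_t=t-\dim(V\cap\R^t)$. Exactly $k-k_t$
indices $j>t$ satisfy $\be_j\notin\R^{j-1}+V$. For these $j$ the translates in
\eqref{conv} have disjoint supports, so $N_j(V)\le bq^{1/p}N_{j-1}(V)$. Since
$N_n(V)\ge\rho$, it follows that
\begin{equation}\label{lower}
 N_t(V)\ge\rho\qquad\text{and}\qquad N_t(V)\ge e^{-o(n)}\rho\,b^{k_t-k}.
\end{equation}

\medskip\noindent\emph{Step 1: a chain of subspaces.}
We construct $\{0\}=Z_0\subseteq\dots\subseteq Z_m$ with
$Z_i\subseteq V\cap\R^{t_i}$ and
\begin{equation}\label{capture}
 N_{t_i}(Z_i)\ge e^{-2\sqrt n}N_{t_i}(V).
\end{equation}
The subspace assigned to $V$ will be $Z_m$.

Let $t=t_i$. Call a coset $C$ of $V\cap\R^t$ in $\R^t$ \emph{heavy} if
$\mu_{[t]}(C)\ge2\theta$. The other cosets contribute at most
$(2\theta)^{p-1}\le\rho^p/2\le N_t(V)^p/2$ to
$N_t(V)^p=\sum_C\mu_{[t]}(C)^p$. For heavy $C$, let $C^\circ$ be the affine
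span of $C\cap H_t$. Since $H_t$ misses $C\setminus C^\circ$, we have
$\mu_{[t]}(C^\circ)\ge\mu_{[t]}(C)/2$.

Start with $Z=Z_{i-1}$. As long as there is a heavy $C$ such that
$C^\circ\cap\Omega_{[t]}$ meets more than $e^{\sqrt n}$ cosets of $Z$, replace
$Z$ by $Z+\dir C^\circ$ and record a \emph{base point} $x_0\in C\cap H_t$. Let
$Z_i$ be the final $Z$. Every heavy $C$ now contains a coset of $Z_i$ of
measure at least $e^{-\sqrt n}\mu_{[t]}(C)/2$. This gives \eqref{capture}.

Each replacement $Z\to Z'$ raises the dimension and has
$\nu(Z',Z)>e^{\sqrt n}$. By Lemma~\ref{chain}, the whole construction uses
$O(\sqrt n\log n)$ base points. Moreover, $Z_i$ is spanned by $Z_{i-1}$ and
vectors $x-x_0$ with $x\in H_{t_i}$ and $x_0$ a base point. We call these
vectors \emph{ordinary}.

\medskip\noindent\emph{Step 2: many indices are slow.}
Let $b'=bq^{1/p}+1/p=b+o(1)$. Call an index $t$ in the $i$th window
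\emph{slow} if $N_t(Z_i)>b'N_{t-1}(Z_i)$. If the window has $n_i$ indices that
are not slow, then \eqref{capture} and \eqref{mono} give
\[
 N_{t_i}(V)\le e^{2\sqrt n}N_{t_i}(Z_i)
 \le e^{2\sqrt n}(b')^{n_i}N_{t_{i-1}}(Z_i)
 \le e^{2\sqrt n}(b')^{n_i}N_{t_{i-1}}(V).
\]
Hence $\rho\le e^{o(n)}b^{\sum_in_i}$.

Call the $i$th window \emph{good} if $\nu(Z_i,Z_{i-1})\le\exp(n^{4/5})$. By
Lemma~\ref{chain}, only $O(n^{1/5}\log n)$ windows are not good, and together
they contain $o(n)$ indices. So the number $\ell$ of slow indices in good
windows satisfies
\begin{equation}\label{slow}
 b^\ell\le e^{o(n)}b^n/\rho .
\end{equation}

\medskip\noindent\emph{Step 3: slow indices give cheap vectors.}
Let $t$ be a slow index in a good window $i$. Write $U=Z_i$, $Z=Z_{i-1}$,
$\nu=\nu(U,Z)$, $g=f_{t-1,U}$ and $f=f_{t-1,Z}$. By \eqref{conv},
\[
 f_{t,U}(y)\le b\max_{a\in\Omega_t}g(y-a\be_t)
 +\sum_{a\ne a'\in\Omega_t}\min\{g(y-a\be_t),\,g(y-a'\be_t)\}.
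\]
The first term has $\ell^p$ norm at most $bq^{1/p}\|g\|_p$. Since $t$ is slow,
there is a nonzero $h\in\Omega_t-\Omega_t$ with
\begin{equation}\label{overlap}
 \sum_y\min\{g(y),g(y+h\be_t)\}^p\ge(pq^2)^{-p}\|g\|_p^p .
\end{equation}

For a coset $y$ of $U$ with $g(y)>0$, the set $y\cap\Omega_{[t-1]}$ meets at
most $\nu$ cosets of $Z$. Choose one of them, $\phi(y)$, with
$f(\phi(y))\ge g(y)/\nu$. The map $\phi$ is injective. For each $y$ that
contributes to \eqref{overlap}, the element
$\phi(y+h\be_t)-\phi(y)-h\be_t$ of $\R^n/Z$ has a representative in
$U\cap(\Omega-\Omega)$. It therefore takes at most $\nu$ values as $y$ varies.
By the pigeonhole principle there is $v\in\R^{t-1}/Z$ such that
$v-h\be_t\in U/Z$ and
\[
 \sum_z\bigl(f(z)f(z+v)\bigr)^{p/2}\ge\nu^{-p-1}(pq^2)^{-p}\|g\|_p^p
 \ge\kappa\|f\|_p^p .
\]
Thus $v\in\Sigma_{t-1}(Z_{i-1})$. We call $v-h\be_t\in Z_i/Z_{i-1}$ the
\emph{cheap} vector of $t$. The cheap vectors of one window are linearly
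independent, because $Z_{i-1}\subseteq\R^{t_{i-1}}$ and their last nonzero
coordinates are in distinct positions $t>t_{i-1}$.

Put $t'=t_{i-1}$. Then $t-1-\dim Z_{i-1}\ge k_{t'}$. By \eqref{mono},
\eqref{capture} and \eqref{lower},
\[
 N_{t-1}(Z_{i-1})\ge b^{n^{3/4}}N_{t'}(Z_{i-1})\ge e^{-o(n)}\rho\,b^{k_{t'}-k}.
\]
So Lemma~\ref{periods} gives
\begin{equation}\label{cheap}
 |\Sigma_{t-1}(Z_{i-1})|\le e^{o(n)}b^k/\rho .
\end{equation}

\medskip\noindent\emph{Step 4: counting.}
For each $i$, extend the cheap vectors of window $i$, if there are any, to a
basis of $Z_i/Z_{i-1}$ by ordinary vectors. In total we have $\dim Z_m$
vectors, of which $\ell$ are cheap.

To specify them, first give the list of base points. For each vector, also give
its window, its type, and either its pair $(t,h)$ or the position of its base
point in the list. These data have $\exp(O(n^{3/2}\log n))$ possible values.
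Then go through the windows in order. An ordinary vector has at most
$|H_{t_i}|\le e^{o(n)}/\rho$ possibilities. A cheap vector is specified by an
element of $\Sigma_{t-1}(Z_{i-1})$. This set is determined by the data already
given, and it obeys \eqref{cheap} whenever those data arise from some
$V\in\mathcal V$.

So for each value of the initial data there are at most
$e^{o(n^2)}\rho^{-\dim Z_m}b^{k\ell}$ possibilities for $Z_m$. Together with
\eqref{slow}, this proves \eqref{goal}. \qed

\section{A small-ball lemma}\label{sec:ball}

Let $\chi(x)=1-2r+2r|\cos(x/2)|$. Suppose that $\xi$ has a basic law whose
support has diameter $1$. Then $\xi$ has two atoms at distance $1$, each of
mass at least $r$, so $|\EE e^{\mathrm ix\xi}|\le\chi(x)$. For $\sigma>0$ and
an integer $L\ge1$, put
\[
 \psi(\sigma,L)=\sup\{\EE\chi(G)^L:\ G\text{ is Gaussian, with any mean and
 with variance at least }\sigma^2\}.
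\]
Modulo $2\pi$, such a $G$ has density bounded in terms of $\sigma$. Also,
$\chi$ is $2\pi$-periodic and $\chi<1$ almost everywhere. Hence
$\psi(\sigma,L)<1$, and $\psi(\sigma,L)\to0$ as $L\to\infty$.

Let $(w_i)_{i\in I}$, with $I\subseteq[n]$, span a real vector space $E$ of
dimension $d\ge1$, and suppose $|I|\ge2dL$. We choose disjoint blocks
$B_1,\dots,B_L\subseteq I$ of size $2d$ in turn. Let $E_l$ be the span of the
$w_i$ with $i\notin B_1\cup\dots\cup B_{l-1}$. Among these indices, choose
$B_l$ to maximize the determinant of $\sum_{i\in B_l}w_iw_i^\top$, computed in
any basis of $E_l$. Break ties lexicographically. Put
\[
 S=B_1\cup\dots\cup B_L,\qquad
 R=\Bigl\{\sum_{i\in B_L}c_iw_i:\ \sum_ic_i^2\le1\Bigr\}.
\]
The set $R$ is convex and symmetric, and the construction commutes with linear
isomorphisms. The blocks are volumetric spanners, as in \cite{BMV}. The use of
H\"older's inequality below goes back to Hal\'asz \cite{Hal}.

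\begin{lemma}\label{ball}
Suppose that $m=\dim E_L\ge1$.
\begin{enumerate}
\item If $j\in I\setminus S$, then $w_j\in R$, and deleting $w_j$ from the
family changes neither $S$ nor $R$.
\item If the $\xi_i$ are independent and have basic laws with supports of
diameter $1$, then
\[
 \sup_{y\in E}\PP\Bigl\{\sum_{i\in S}\xi_iw_i\in y+R\Bigr\}
 \le2\,\psi\Bigl(\frac m{4d},L\Bigr)^{m/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The maximal determinant is positive, so the vectors of $B_l$ span $E_l$.
Deleting an index outside $S$ thus changes none of the spaces $E_l$ and none
of the chosen maximizers.

Let $j\notin B_1\cup\dots\cup B_l$. In a basis of $E_l$, put
$\Gamma=\sum_{i\in B_l}w_iw_i^\top$ and $\Gamma'=\Gamma+w_jw_j^\top$. For
$i\in B_l\cup\{j\}$, put $\tau_i=w_i^\top(\Gamma')^{-1}w_i$. These $2d+1$
numbers sum to $\dim E_l\le d$, and
$\det(\Gamma'-w_iw_i^\top)=(1-\tau_i)\det\Gamma'$. By maximality $\tau_j$ is
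the smallest of them, so $\tau_j\le1/2$. Therefore
$1+w_j^\top\Gamma^{-1}w_j=\det\Gamma'/\det\Gamma\le2$. Taking
$c_i=w_i^\top\Gamma^{-1}w_j$, we obtain
\begin{equation}\label{spanner}
 w_j=\sum_{i\in B_l}c_iw_i,\qquad\sum_ic_i^2\le1 .
\end{equation}
The case $l=L$ completes the proof of (1).

For (2), identify $E_L$ with $\R^m$ so that $\sum_{i\in B_L}w_iw_i^\top=I_m$.
Then $R$ is the unit ball. Fix a linear projection $P$ of $E$ onto $E_L$. Let
$v_i=Pw_i$, and let $W_l$ be the $m\times2d$ matrix with columns $v_i$,
$i\in B_l$. By \eqref{spanner} for $l<L$, and trivially for $l=L$, we have
$W_L=W_lC_l$, where the columns of $C_l$ have norm at most $1$. Thus
$I_m=W_lC_lW_L^\top$ and $\|C_lW_L^\top\|_{\rm HS}\le\sqrt{2d}$. For every
orthogonal projection $Q$ of rank at least $m/2$,
\[
 m/2\le\tr(QW_lC_lW_L^\top)\le\sqrt{2d}\,\|QW_l\|_{\rm HS}
 \le2d\max_{i\in B_l}|Qv_i| .
\]
So we can successively pick $\lceil m/2\rceil$ of the vectors $v_i$,
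$i\in B_l$, each at distance at least $\sigma=m/(4d)$ from the span of those
picked before it.

Let $G$ be a standard Gaussian vector in $\R^m$. Its inner product with a
picked vector, conditional on its inner products with the earlier ones, is
Gaussian with variance at least $\sigma^2$. Hence
$\EE\prod_{i\in B_l}\chi(\langle G,v_i\rangle)^L\le\psi(\sigma,L)^{m/2}$ for
every $l$. Put $Y=\sum_{i\in S}\xi_iv_i-Py$. The probability in (2) is at most
\[
 \PP\{|Y|\le1\}\le2\,\EE e^{-|Y|^2/2}=2\,\EE e^{\mathrm i\langle G,Y\rangle}
 \le2\,\EE\prod_{l=1}^L\prod_{i\in B_l}\chi(\langle G,v_i\rangle).
\]
H\"older's inequality over the $L$ blocks finishes the proof.
\end{proof}

\section{Small corank}\label{sec:small}

\begin{proposition}\label{small}
For every $\beta\in(b,1)$ there is $\alpha=\alpha(b,\beta)>0$ such that, for
$n$ large in terms of $b,\beta$ and for $1\le k\le\alpha n$,
\[
 \PP\{\rank A=n-k\}\le3(2n)^k\beta^{nk}.
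\]
\end{proposition}

Let $\mathsf h(x)=-x\log x-(1-x)\log(1-x)$. Choose $\delta\in(0,1/4)$ and then
$\gamma\in(0,\delta/2)$ so that
\begin{equation}\label{consts}
 e^{\mathsf h(\delta)}2^\delta b^{(1-\delta)^2}\le\beta,\qquad
 e^{\mathsf h(4\gamma)}b^{1-5\gamma}\le e^{-\gamma}\beta .
\end{equation}

\subsection{Two easy cases}
By Lemma~\ref{complete} with $Z=\{0\}$, the event that $\codim V_A=k$ and
$\max_j\mu^j(V_A)\le2\beta^n$ has probability at most $(2n)^k\beta^{nk}$.

Call a subspace $V$ of codimension $k$ \emph{spread} if, whenever
$|J|\le\delta n$, the images of the $\be_i$, $i\notin J$, span a subspace of
$\R^n/V$ of dimension at least $\delta k$. This dimension equals
$k-\dim(V^\perp\cap\R^J)$. Suppose that $V_A$ has codimension $k$ and is not
spread. Then there is a set of $\lfloor\delta n\rfloor$ rows of $A$, some
$\lceil(1-\delta)k\rceil$ of which lie in the span of the rest of the set. By
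Odlyzko's bound and \eqref{consts}, this has probability at most
\[
 e^{\mathsf h(\delta)n}\,2^{\delta n}\,b^{(1-\delta)^2nk}\le\beta^{nk}.
\]

There are $O_b(n^2)$ classes, and $b<\beta$. So it remains to prove, for a
fixed class $\mathcal V(k,\mu,\rho)$ with $\rho\ge\beta^n$, that
\begin{equation}\label{remain}
 \PP\{V_A\in\mathcal V\text{ and }V_A\text{ is spread}\}\le2b^{nk}.
\end{equation}

\subsection{Stable flats and balanced coordinates}
Let $F\subseteq\R^I$ be a flat with $\mu_I(F)>0$. Call $F$ \emph{stable} if
\[
 \mu_I(F')\le e^{-(\dim F-\dim F')/n}\mu_I(F)
 \qquad\text{for all flats }F'\subseteq F.
\]
For each flat $G\subseteq\R^I$ of positive measure, fix a flat $F\subseteq G$
that maximizes $\mu_I(F)e^{-\dim F/n}$, and call it the \emph{core} of $G$.
The core is stable, and
\begin{equation}\label{core}
 \mu_I(F)\ge e^{-(\dim G-\dim F)/n}\mu_I(G).
\end{equation}

\begin{lemma}\label{stable}
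Fix a flat $F'\subseteq\R^I$. Let $F\supseteq F'$ be stable, with
$\mu_I(F)\ge\theta$ and $\dim F=\dim F'+\Delta$. Then $F'$ and $\Delta$
independent samples from $\mu_I$ have affine span $F$ with probability at
least $\Delta!\,(\theta/2n)^\Delta\ge e^{-2n}\theta^\Delta$. In particular,
there are at most $\min\{(2n)^\Delta,e^{2n}\}\,\theta^{-\Delta}$ such flats
$F$.
\end{lemma}

\begin{proof}
If the current span has codimension $j\ge1$ in $F$, then the next sample lies
in $F$ and outside the current span with probability at least
$(1-e^{-j/n})\theta\ge j\theta/(2n)$. Multiply over $j=\Delta,\dots,1$. For
the last statement, note that these events are disjoint for distinct $F$.
\end{proof}

Call $j\in I$ \emph{balanced} for $F$ if $\PP\{X_j=a\mid X_I\in F\}\le1-\gamma$
for every $a$.

\begin{lemma}\label{balanced}
If $|I|\ge(1-\gamma)n$ and $\mu_I(F)\ge\beta^n/e$, then at least $\gamma n$
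coordinates are balanced for $F$.
\end{lemma}

\begin{proof}
Suppose not. Let $x_j$ be a most likely value of $X_j$ given $X_I\in F$.
Conditional on $X_I\in F$, the expected Hamming distance from $X_I$ to $x$ is
at most $2\gamma n$. So this distance is at most $4\gamma n$ with conditional
probability at least $1/2$. Hence
$\mu_I(F)\le2e^{\mathsf h(4\gamma)n}b^{(1-5\gamma)n}\le2e^{-\gamma n}\beta^n$,
which is a contradiction for large $n$.
\end{proof}

\subsection{Fixing coordinates one at a time}
Define $c>0$ by $e^{-c}=\psi(1/4,1)^{1/2}$. Let $M$ be a large constant, to be
chosen at the end in terms of $b$ and $\gamma$ only. Choose $L_0$ with
$\psi(\delta c/(4M),L_0)^{\delta/2}\le e^{-M}$, and put
\[
 \eta=\frac{\gamma}{8L_0},\qquad
 \alpha=\frac{\gamma\eta}{2\log(1/b)},\qquad T=\lfloor\gamma n/2\rfloor .
\]
For large $n$ we have $\eta n\le\gamma n/8\le T/2$.

Let $V\in\mathcal V$ be spread. We construct sets $I_t\subseteq[n]$ of size
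$n-t$ and stable flats $F_t\subseteq\R^{I_t}$, and we write
$d_t=|I_t|-\dim F_t$. Start with $I_0=[n]$, and let $F_0$ be the core of $V$.
Stop as soon as $d_t>\eta n$ or $t=2T$. Otherwise, step $t$ is as follows.

For $i\in I_t$, let $w_i$ be the image of
$\operatorname{diam}(\Omega_i)\be_i$ in $\R^{I_t}/\dir F_t$. Apply the
construction of Section~\ref{sec:ball} to these vectors, with $L=1$ if
$cd_t\ge Mk$ and with $L=L_0$ otherwise. This gives sets $S_t$ and $R_t$, with
$|S_t|\le2\eta nL_0=\gamma n/4$. Call an index \emph{admissible} if it lies in
$I_t\setminus S_t$ and is balanced for $F_t$. Choose an admissible $j_t$, put
$I_{t+1}=I_t\setminus\{j_t\}$, and consider the sections
\[
 G_a=\{x\in\R^{I_{t+1}}:\ x+a\be_{j_t}\in F_t\},\qquad a\in\Omega_{j_t}.
\]
Coordinate $j_t$ is not constant on $F_t$, so these are parallel flats of
codimension $d_t$ in $\R^{I_{t+1}}$. Let $a_t$ be the least $a$ that maximizes
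$\mu_{I_{t+1}}(G_a)$. This maximum is at least $\mu_{I_t}(F_t)$. Let $F_{t+1}$
be the core of $G_{a_t}$.

By construction and \eqref{core},
\begin{equation}\label{inv}
 k\le d_0\le d_1\le\cdots,\qquad\dir F_t\subseteq V,\qquad
 \mu_{I_t}(F_t)\ge\rho e^{-(d_t-k)/n}\ge\rho/e .
\end{equation}
So by Lemma~\ref{balanced}, every step has at least $\gamma n/2$ admissible
indices.

We claim that at every step, in the quotient $\R^{I_t}/\dir F_t$,
\begin{equation}\label{gain}
 \sup_y\PP\{X_{I_{t+1}}\in y+R_t\}\le2\exp(-\max\{cd_t,Mk\}).
\end{equation}
Since $S_t\subseteq I_{t+1}$, we may condition on the coordinates outside
$S_t$ and apply Lemma~\ref{ball}(2). If $cd_t\ge Mk$, then $L=1$ and $m=d_t$,
so the bound is $2e^{-cd_t}$. Suppose instead that $cd_t<Mk$. At most
$2T+|S_t|\le\delta n$ indices of $[n]$ lie outside $I_t\setminus S_t$. Since
$V$ is spread and $\dir F_t\subseteq V$, we get $m\ge\delta k$, and hence
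$m/(4d_t)\ge\delta c/(4M)$. By the choice of $L_0$, the bound is at most
$2e^{-Mk}$. This proves \eqref{gain}.

Next we fix the indices $j_t$ in advance. Choose $j_0,\dots,j_{2T-1}$
independently and uniformly from $[n]$. For each spread $V\in\mathcal V$, with
probability at least $(\gamma/2)^n$, every index used before the process stops
is admissible. In that case we call $V$ \emph{compatible} with the sequence.
By averaging, there is a deterministic sequence for which
\begin{equation}\label{compat}
 \PP\{V_A\in\mathcal V\text{ is spread}\}
 \le(2/\gamma)^n\,\PP\{V_A\in\mathcal V\text{ is spread and compatible}\}.
\end{equation}
Fix this sequence. The sets $I_t$ no longer depend on $V$. We split the
right-hand side of \eqref{compat} into two parts and show that each is at most
$b^{nk}$.

\subsection{The process stops with $d_t>\eta n$}
Fix the stopping time $t$ and the value $d=d_t$, and put $n'=n-t$. For
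$x\in\Omega_{I_t}$, consider the $n'\times n'$ matrix whose columns are
independent copies of $X_{I_t}-x$. Its entries are independent and have basic
laws. Let $F\ni x$ be a stable flat in $\R^{I_t}$ of codimension $d$ and
measure at least $\rho/e$. By Lemma~\ref{stable} with $F'=\{x\}$, the column
span of this matrix equals $\dir F$ with probability at least
$e^{-2n}(\rho/e)^{n'}$. These events are disjoint for distinct $F\ni x$, and
each of them forces corank $d$.

By Proposition~\ref{large}, the number of possible $F_t$ is therefore at most
$q^ne^{3n}\rho^{-n'}b^{n'd}e^{o(n^2)}$. Their weight is at most
\[
 e^{o(n^2)}(b^{n'}/\rho)^d\le\exp(-\gamma\eta n^2+o(n^2)),
\]
because $b^{n'}\le b^{(1-\gamma)n}\le e^{-\gamma n}\rho$ by \eqref{consts}. On
the other hand, $b^{nk}\ge\exp(-\gamma\eta n^2/2)$ for $k\le\alpha n$. Summing
over $t$ and $d$ and using \eqref{weight}, we see that this case contributes
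at most $b^{nk}$ for large $n$.

\subsection{The process reaches time $2T$ with $d_{2T}\le\eta n$}
Fix the nondecreasing sequence $d_0,\dots,d_{2T}$. There are at most $4^n$
choices. We count the possible $F_0$ by running the process backwards. Below,
$C_1,C_2,C_3$ depend only on $b$ and $\gamma$, and not on $M$.

Call step $t$ \emph{clean} if $d_{t+1}=d_t$. At most $\eta n\le T/2$ steps are
not clean, so each of $[0,T)$ and $[T,2T)$ contains at least $T/2$ clean
steps. Suppose that $F_{t+1}$ is given. There are $q$ choices for $a_t$.

If step $t$ is not clean, put
$\Delta=\dim F_t-\dim F_{t+1}=1+d_{t+1}-d_t\le2(d_{t+1}-d_t)$. Since
$F_t\supseteq F_{t+1}+a_t\be_{j_t}$, Lemma~\ref{stable} and \eqref{inv} show
that the number of possible $F_t$ is at most
\begin{equation}\label{dirty}
 q\,n^{2(d_{t+1}-d_t)}(2e/\rho)^\Delta .
\end{equation}

If step $t$ is clean, then $F_{t+1}=G_{a_t}$, and inclusion induces an
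isomorphism
\[
 \R^{I_{t+1}}/\dir F_{t+1}\longrightarrow\R^{I_t}/\dir F_t .
\]
Identify these two spaces. Then $F_{t+1}$ determines the vectors $w_i$ with
$i\ne j_t$. Since $j_t\notin S_t$, Lemma~\ref{ball}(1) shows that $F_{t+1}$
also determines $R_t$, and that $w_{j_t}\in R_t$.

Because $j_t$ is balanced, there is $a\ne a_t$ with
$\mu_{I_{t+1}}(G_a)\ge\gamma\rho/(eq)$. The flat $F_t$ is the affine span of
$F_{t+1}+a_t\be_{j_t}$ and $G_a+a\be_{j_t}$, so it suffices to count the
triples $(a_t,a,G_a)$. Regard $G_a$ and $F_{t+1}$ as points of the quotient.
Their difference is the image of $(a_t-a)\be_{j_t}$, which lies in
$[-1,1]\,w_{j_t}\subseteq R_t$. Thus $G_a$ is an atom of mass at least
$\gamma\rho/(eq)$ inside the known set $F_{t+1}+R_t$, whose total mass is
bounded by \eqref{gain}. Hence the number of possible $F_t$ is at most
\begin{equation}\label{clean}
 C_1\rho^{-1}\exp(-\max\{cd_t,Mk\}).
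\end{equation}

Let $s\in\{T,2T\}$. By Lemma~\ref{stable}, with $F'$ a point of
$\Omega_{I_s}$, there are at most $q^ne^{3n}\rho^{-\dim F_s}$ possible $F_s$.
Multiplying by \eqref{dirty} or \eqref{clean} for each $t<s$, we find that the
possible $F_0$ have weight at most
\begin{equation}\label{total}
 e^{C_2n}\,n^{2d_s}\exp\Bigl(-\sum_{t<s,\ t\text{ clean}}\max\{cd_t,Mk\}\Bigr).
\end{equation}
If $d_T\le n/\log n$, take $s=T$, so that $n^{2d_s}\le e^{2n}$. Otherwise take
$s=2T$. In that case the clean steps in $[T,2T)$ contribute a factor at most
$\exp(-cTn/(2\log n))\le n^{-2n}$, which cancels $n^{2d_s}$. In both cases,
the clean steps in $[0,T)$ show that \eqref{total} is at most
$\exp((C_2+2)n-MkT/2)$.

Now sum over the sequences $(d_t)$ and use \eqref{weight}. This case
contributes at most $\exp(C_3n-M\gamma nk/8)$ to the right-hand side of
\eqref{compat}. With $M=8(C_3+\log(1/b))/\gamma$, this is at most $b^{nk}$.
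This proves \eqref{remain}, and with it Proposition~\ref{small}. \qed

\section{Proofs of the main results}

We may assume that $b+\varepsilon<1$.

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that the entries have basic laws. Let $\alpha$ be given by
Proposition~\ref{small} for $\beta=b+\varepsilon/4$. Use that proposition for
$k\le\alpha n$, and Proposition~\ref{large} for $k>\alpha n$. For large $n$,
this gives $\PP\{\rank A=n-k\}\le(b+\varepsilon/2)^{nk}$ for all
$1\le k\le n$. Summing a geometric series,
\[
 \PP\{\rank A\le n-k\}\le2(b+\varepsilon/2)^{nk}\le(b+\varepsilon)^{nk}.
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{iid}]
Only the lower bounds remain. If $\xi$ is uniform on a finite set, the first
$k+1$ rows are equal with probability $b^{nk}$. If $\PP\{\xi=0\}=b$, the first
$k$ rows vanish with probability $b^{nk}$. In general, all entries of the
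first $k+1$ rows equal a given most likely value with probability
$b^{n(k+1)}$, which is $(b+o(1))^{nk}$ when $k\to\infty$. Each of these events
forces $\rank A\le n-k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rect}]
Put $\beta=b+\varepsilon/2$, and expose the columns in order. Suppose that
$\rank A\le n-k$ and that exactly $i$ of the last $N-n$ columns raise the
rank. Then the first $n$ columns have rank at most $n-k-i$. Each of the other
$N-n-i$ later columns lies in the span of its predecessors, which has
codimension at least $k$. By Theorem~\ref{main} and Odlyzko's bound,
\[
 \PP\{\rank A\le n-k\}\le\sum_i\binom{N-n}i\beta^{n(k+i)}\beta^{k(N-n-i)}
 \le\beta^{Nk}(1+\beta^{n-k})^N .
\]
Finally, $(1+\beta^{n-k})^{1/k}\le\max\{1+\beta^{n/2},2^{2/n}\}$, which tends
to $1$ as $n\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BMV} A. Bhaskara, S. Mahabadi and A. Vakilian, \emph{Tight bounds for
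volumetric spanners and applications}, NeurIPS 2023.

\bibitem{BVW} J. Bourgain, V. Vu and P. M. Wood, \emph{On the singularity
probability of discrete random matrices}, J. Funct. Anal. 258 (2010),
559--603.

\bibitem{Erd} P. Erd\H os, \emph{On a lemma of Littlewood and Offord}, Bull.
Amer. Math. Soc. 51 (1945), 898--902.

\bibitem{Hal} G. Hal\'asz, \emph{Estimates for the concentration function of
combinatorial number theory and probability}, Period. Math. Hungar. 8 (1977),
197--211.

\bibitem{HSW} X. Hu, Z. Song and X. Wu, \emph{Sharp singularity asymptotics
for discrete random matrices}, arXiv:2609.39463.

\bibitem{HKS} Z. Hunter, M. Kwan and L. Sauermann, \emph{Exponential
anticoncentration of the permanent}, preprint, 2025.

\bibitem{HKSS} Z. Hunter, M. Kwan, L. Sauermann and M. Sawhney, \emph{On
random matrices with large corank}, arXiv:2510.12933.

\bibitem{JSS1} V. Jain, A. Sah and M. Sawhney, \emph{Singularity of discrete
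random matrices}, Geom. Funct. Anal. 31 (2021), 1160--1218.

\bibitem{JSS2} V. Jain, A. Sah and M. Sawhney, \emph{Rank deficiency of random
matrices}, Electron. Commun. Probab. 27 (2022).

\bibitem{KKS} J. Kahn, J. Koml\'os and E. Szemer\'edi, \emph{On the
probability that a random $\pm1$-matrix is singular}, J. Amer. Math. Soc. 8
(1995), 223--240.

\bibitem{LYY} H. Liang, K. Yu and T. Yu, \emph{Exponential singularity and
rank bounds for random symmetric matrices}, arXiv:2610.39424.

\bibitem{Lit} N. Littlestone, \emph{Learning quickly when irrelevant
attributes abound: a new linear-threshold algorithm}, Machine Learning 2
(1988), 285--318.

\bibitem{Odl} A. M. Odlyzko, \emph{On subspaces spanned by random selections
of $\pm1$ vectors}, J. Combin. Theory Ser. A 47 (1988), 124--133.

\bibitem{Pol} A. R. Polavarapu, \emph{Exponential rank bounds for random
matrices}, arXiv:2606.25204.

\bibitem{Rud} M. Rudelson, \emph{A large deviation inequality for the rank of
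a random matrix}, Ann. Probab. 52 (2024).

\bibitem{SW} Z. Song and H. Wang, \emph{Rank deficiency of Bernoulli random
matrices for growing corank}, arXiv:2607.00495.

\bibitem{Tik} K. Tikhomirov, \emph{Singularity of random Bernoulli matrices},
Ann. of Math. 191 (2020), 593--634.

\bibitem{Vu} V. Vu, \emph{Recent progress in combinatorial random matrix
theory}, Probab. Surv. 18 (2021), 179--200.

\bibitem{ZP} D. Zhelezov and D. P\'alv\"olgyi, \emph{Query complexity and the
polynomial Freiman--Ruzsa conjecture}, arXiv:2003.04648.

\end{thebibliography}

\end{document}
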